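\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notat}[lemma]{Notation}
\newtheorem{constr}[lemma]{Construction}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bG}{\mathbf{G}}
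\newcommand{\sW}{\mathsf{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Motivic lifts of the canonical construction modulo $p$\\ for exceptional Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(G,\X)$ be an adjoint Shimura datum. The local systems attached to representations of $G$ are expected to come from motives, but for groups of type $E_6$ and $E_7$ no such motives have been found. We construct them in characteristic $p$. For large $p$, we show that the local system of a representation, tensored with the cohomology of a supersingular elliptic curve, is the $H^1$ of an abelian scheme over the special fibre exactly when its $\mu$-ordinary slopes lie in $[-\frac12,\frac12]$. If at most half of the real places in each Frobenius orbit are non-compact, this applies to the adjoint representation. Then every local system given by the canonical construction is of geometric origin modulo $p$, and the special fibre has a finite map to a Siegel modular variety. This includes Shimura varieties of types $E_6$, $E_7$ and mixed type $D$.
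\end{abstract}

\section{Introduction}

Let $(G,\X)$ be a Shimura datum and $K\le G(\A_f)$ a neat open compact subgroup. Under a mild condition on the centre, the \emph{canonical construction} sends $V\in\Rep(G)$ to a variation of Hodge structure and to lisse $\ell$-adic sheaves $\V_\ell$ on the Shimura variety. Following Deligne \cite{Del}, one expects these to be the realisations of a family of motives.

For data of PEL-type, Ancona \cite{Anc} has lifted the canonical construction to relative Chow motives. Torzewski \cite{Tor} studied the functoriality of this lift, and constructed one for arbitrary data on the representations of Hodge type $\{(-1,0),(0,-1)\}$. Both use abelian schemes, as does Milne's description of Shimura varieties of abelian type as moduli of motives \cite{Mil}. By the classification of Satake and Deligne \cite[Sec.\ 1.3]{Del}, complex abelian schemes cannot reach the groups of type $E_6$, $E_7$ or mixed type $D$. For these it is not known whether the $\V_\ell$ occur in the cohomology of any family of varieties.

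We show that in characteristic $p$ abelian schemes do reach these groups. Let $G=\operatorname{Res}_{F/\Q}H$, with $H$ absolutely simple, adjoint, not of type $A$, and compact at some real place of $F$. Let $v\mid p$ be a place of the reflex field and $X$ the geometric special fibre at $v$. On $X$ we have the sheaves $\V_\ell$ for $\ell\ne p$ and an $F$-isocrystal $\V_\cris$. Let $\bar\mu$ be the average of the Frobenius conjugates of the dominant Hodge cocharacter. Call $V$ \emph{small at $v$} if
\[ |\langle\lambda,\bar\mu\rangle|\le\tfrac12\qquad\text{for every weight $\lambda$ of $V$.} \]
Fix a supersingular elliptic curve $E_0$ over $\bar\F_p$.

\begin{theorem}\label{main}
For all but finitely many $v$ the following holds. There is a $\Q$-linear contravariant functor $V\mapsto A(V)$, from representations small at $v$ to abelian schemes over $X$ up to isogeny, with natural isomorphisms
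\[ H^1_\ell(A(V))\cong\V_\ell\otimes H^1_\ell(E_0)\quad(\ell\neq p),\qquad H^1_\cris(A(V))\cong\V_\cris\otimes H^1_\cris(E_0). \]
These are compatible with prime-to-$p$ Hecke correspondences and with an action of $\End(E_0)\otimes\Q$ on $A(V)$. Conversely, if $\V_\cris\otimes H^1_\cris(E_0)$ is the $H^1_\cris$ of an abelian scheme over $X$, then $V$ is small at $v$.
\end{theorem}

Removing the factor $H^1(E_0)$ gives a functor to relative Chow motives over $X$ which lifts the canonical construction on small representations (Corollary \ref{chow}). This is the counterpart modulo $p$ of \cite[Thm.\ 1.1]{Tor}. The difference is that an adjoint group has no non-zero representation of Hodge type $\{(-1,0),(0,-1)\}$, whereas it can have faithful small ones.

Indeed, an isomorphism $\C\cong\bar\Q_p$ inducing $v$ lets Frobenius permute the real places of $F$. Call $v$ \emph{sparse} if, in each orbit, $H$ is non-compact at no more than half of the places. This says precisely that the adjoint representation $\g$ is small (Lemma \ref{sparse}). For example, suppose that $H$ is non-compact at exactly one place. Then there is a sparse $v$ above every large prime which does not split completely in $F$.

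\begin{theorem}\label{main2}
For all but finitely many sparse $v$:
\begin{enumerate}[i)]
\item For every $V\in\Rep(G)$, the sheaves $\V_\ell$ and the $F$-isocrystal $\V_\cris$ on $X$ are of geometric origin. They are direct summands of sums of copies of the relative cohomology of powers of $A(\g)$, up to Tate twist.
\item If the level away from $p$ is small enough, then $A(\g)$ defines a finite morphism from $X$ to a moduli space of polarised abelian varieties of dimension $\dim G$.
\end{enumerate}
\end{theorem}

To our knowledge these are the first Shimura varieties of type $E_6$ or $E_7$, in any characteristic, whose canonical local systems are shown to be of geometric origin. Their integral models and crystalline realisations are due to Bakker--Shankar--Tsimerman \cite{BST} and Madapusi--Youcis \cite{MY}, and we rely on these. Klevdal--Patrikis \cite{KP} proved that the $\V_\ell$ form a compatible system. Lafforgue's theorem \cite{Laf} gives geometric origin after restriction to a curve over a finite field, but says nothing about $X$ itself.

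The proof has three steps. First, we spread the Hodge filtration over the compact places to obtain a $p$-divisible group on $X$ (Section \ref{s:bt}). Next, Hasse invariants cut out a complete intersection curve $Z$ inside the basic locus (Section \ref{s:curve}). By lifting fixed points of Hecke operators to characteristic zero we find a canonical $\Q$-structure on the realisations along $Z$ (Section \ref{s:rat}), and hence a family of supersingular abelian varieties over $Z$. Finally, the Serre--Tate theorem extends this family to the formal neighbourhood of $Z$, and a Lefschetz theorem extends it to $X$ (Section \ref{s:alg}).

Several of these ideas have precedents. Krishnamoorthy--P\'al \cite{KrP} combine Serre--Tate theory with Lefschetz theorems to extend abelian schemes from ample curves. In their setting the abelian scheme on the curve comes from Drinfeld's work in rank two. Moving a Hodge cocharacter between places above one prime underlies the exotic Hecke correspondences of \cite{TX,XZ,vHS}, which start from an existing abelian scheme. The curve $Z$ is the analogue of one used by Oort \cite{Oort} in the Siegel case, and studying Hecke stabilisers of supersingular points is a method of Chai and Oort.

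We prove nothing about motives in characteristic zero, or about geometric origin at places which are not sparse. Nor do we obtain a $\otimes$-functor to Chow motives on all of $\Rep(G)$ (see Remark \ref{limits}).

\section{The canonical construction modulo $p$}

\begin{notat}
Throughout, $(G,\X)$ and $K$ are as in Theorem \ref{main}, $E$ is the reflex field and $d=\dim\X\ge3$. As $G$ is anisotropic, its Shimura varieties are projective. We freely discard finitely many $v$, depending only on $(G,\X)$ and $K$. So $K=\cG(\Z_p)K^p$ for a reductive model $\cG/\Z_p$ of $G$. Put $\bG=G(\A_f^p)$.

Let $k=\bar\F_p$, $W=W(k)$ and $L=W[1/p]$, with Frobenius $\sigma$, and fix an embedding $E\to L$ inducing $v$. Fix a Borel pair of $\cG$, with torus $T_0$ and geometric Weyl group $\sW$. Let $\mu\in X_*(T_0)$ be the dominant Hodge cocharacter, with the sign for which $\Fil^j$ is the sum of its weight spaces of weight $\ge j$. It is minuscule, and $\bar\mu$ is the average of its $\sigma$-orbit. All representations of $G$ are over $\Q$.
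\end{notat}

We use the following results of \cite{BST} and, in the Tannakian form stated here, of \cite{MY}.

\begin{theorem}\label{models}
For all but finitely many $v$:
\begin{enumerate}[i)]
\item The Shimura variety of level $K$ has a smooth projective model $\cS$ over $\mathcal O_{E_v}$ with ample canonical bundle. The prime-to-$p$ tower extends to a pro-\'etale $K^p$-torsor $\tilde\cS\to\cS$, and the action of $\bG$ extends to $\tilde\cS$.
\item The $p$-adic local systems of the canonical construction are crystalline. Their filtered $F$-isocrystals come from a $\cG$-torsor $\cP$ on the $p$-adic completion of $\cS_W$, with an integrable connection, a filtration of type $\mu$ and a Frobenius $\Phi$, all $\bG$-equivariant on the tower. It is strongly divisible: \'etale locally, given a Frobenius lift and a trivialisation in which $\mu$ splits the filtration, $\Phi=g\cdot\sigma(\mu)(p)$ for a section $g$ of $\cG$.
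\item The Kodaira--Spencer map $T\cS\to\g_\cP/\Fil^0$ is an isomorphism.
\end{enumerate}
\end{theorem}

\begin{constr}
Put $X=\cS_k$ and $\tilde X=\tilde\cS_k$. For $Y\subset X$, write $\tilde Y$ for its preimage in $\tilde X$. The torsor $\tilde X\to X$ defines $\V_\ell$ for $\ell\ne p$, and $\cP$ defines $\V_\cris$. These are $\otimes$-functors of $V$ and are $\bG$-equivariant on $\tilde X$.

For $z\in\tilde X(k)$ let $\Gamma_z\le\bG$ be its stabiliser. It is discrete because $K^p$ acts freely, and it acts on all the fibres at $z$.
\end{constr}

\begin{lemma}\label{sparse}
The representation $\g$ is small at $v$ if and only if $v$ is sparse.
\end{lemma}
\begin{proof}
The simple factors of $G_L$ are indexed by the real places of $F$. The highest root of a factor pairs with $\mu$ to $1$ if the place is non-compact, and to $0$ otherwise. Its pairing with $\bar\mu$ is therefore the proportion of non-compact places in the Frobenius orbit.
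\end{proof}

\section{Small representations and $p$-divisible groups}\label{s:bt}

\begin{notat}
Write $\phi$ for absolute Frobenius. A \emph{lattice} in an $F$-isocrystal on $X$ is a locally free subcrystal which generates it. If $\cL$ is a lattice, then so is the image $\Phi(\cL)$ of $\phi^*\cL$. Choose a basis $e_0,e_1$ of $H^1_\cris(E_0/W)$ with $\Phi e_0=e_1$ and $\Phi e_1=pe_0$.
\end{notat}

\begin{lemma}\label{bt}
If $V$ is small, there is a $p$-divisible group $\cH$ on $X$ with $F$-isocrystal $\V_\cris\otimes H^1_\cris(E_0)$. If $V=\g$, it can be chosen so that it is not constant along any non-constant map from a smooth projective curve to $X$.
\end{lemma}
\begin{proof}
Decompose $V_L=\bigoplus V_\lambda$ according to highest weight. Choose $\cG$-stable $W$-lattices in the $V_\lambda$ which are permuted by $\sigma$. Our isocrystal is then a sum of pieces indexed by pairs $(\lambda,\epsilon)$, where $\epsilon\in\{0,1\}$ records the basis vector $e_\epsilon$, and each piece has a lattice. Frobenius sends $(\lambda,\epsilon)$ to $(\sigma\lambda,1-\epsilon)$. We treat one orbit at a time, and write its lattices as $\cL_i$ for $i\in\Z/n$.

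Let $i$ correspond to $(\lambda,\epsilon)$, and let $w_0\in\sW$ be the longest element. By strong divisibility, $\cL_{i+1}$ locally has a basis $(x_j)$ such that $\Phi(\cL_i)$ has basis $(p^{c_j}x_j)$, where
\[ a_i:=\langle w_0\lambda,\mu\rangle+\epsilon\ \le\ c_j\ \le\ \langle\lambda,\mu\rangle+\epsilon=:b_i. \]
Summing over the orbit and using smallness,
\[ \sum a_i=n\big(\tfrac12+\langle w_0\lambda,\bar\mu\rangle\big)\ge0,\qquad \sum b_i=n\big(\tfrac12+\langle\lambda,\bar\mu\rangle\big)\le n. \]
Rescaling the $\cL_i$ by powers of $p$ does not change these sums, so we may arrange that all $a_i\ge0$. After increasing one of the bounds $b_i$, we have
\[ p^{b_i}\cL_{i+1}\subset\Phi(\cL_i)\subset\cL_{i+1},\qquad b_i\ge 0,\qquad\sum b_i=n. \]

For $s\ge0$ define
\[ \cL_{i+1}^{(s)}=\begin{cases}\Phi(\cL_i)+p^s\cL_{i+1}&\text{if }s\le b_i,\\ \Phi(\cL_i^{(s-b_i)})&\text{if }s> b_i.\end{cases} \]
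The recursion terminates because $\sum b_i>0$. The local bases above show that these subcrystals are locally free. By induction,
\[ p\cL_i^{(s)}\subset\cL_i^{(s+1)}\subset\cL_i^{(s)},\qquad\Phi(\cL_i^{(s)})=\cL_{i+1}^{(s+b_i)}. \]
As $\sum b_i=n$, there are integers $s_i\ge0$, for $i\in\Z/n$, with $s_{i+1}=s_i+b_i-1$. Put $\cM_i=\cL_i^{(s_i)}$. Then $\Phi(\cM_i)=\cL_{i+1}^{(s_{i+1}+1)}$ lies between $p\cM_{i+1}$ and $\cM_{i+1}$. The sum of all the $\cM_i$ is thus a Dieudonn\'e crystal. On a smooth $k$-scheme, Dieudonn\'e crystals are equivalent to $p$-divisible groups \cite[Main Thm.\ 1]{dJ1}, so we obtain $\cH$.

Now let $V=\g$, start from the lattice $\operatorname{Lie}\cG$, and suppose that $\cH$ is constant on a curve $C\to X$. Then all the lattices $\Phi^r(\cM_{i-r})=\cL_i^{(s_i+r)}$ are constant on $C$. For $r$ large, every $\Phi^r(\cL_j)$ is one of them. Hence the $F$-crystal $\phi^{r*}\g_\cP$ is constant on $C$. By strong divisibility it determines the pullback of the Hodge filtration under $\phi^{r+1}$. So $\phi^{(r+1)*}TX$ is trivial on $C$, by Theorem \ref{models} {\it iii)}. The canonical bundle is ample, so $C\to X$ is constant.
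\end{proof}

\section{Algebraisation of abelian schemes}\label{s:alg}

\begin{notat}
In this section $Y$ is any smooth connected projective $k$-variety of dimension $d\ge2$, and $\pi\colon Y\to\PP^d$ is a finite morphism. Let $C$ be the reduced preimage of a line and $\hat Y$ the completion of $Y$ along $C$. Let $C'$ be the seminormalisation of $C$. It is obtained from the normalisation by identifying the points with the same image in $C$.

The curve $C$ meets every divisor, so the complement of any open neighbourhood of $C$ has codimension at least two.
\end{notat}

\begin{lemma}\label{g3}
The curve $C$ is connected. Every morphism from $\hat Y$ to a quasi-projective $k$-scheme extends to an open neighbourhood of $C$. If $\mathcal E$ is a vector bundle on an open $U\supset C$, then $H^0(U,\mathcal E)=H^0(\hat Y,\hat{\mathcal E})$.
\end{lemma}
\begin{proof}
Hironaka and Matsumura show that every formal rational function on $\PP^d$ along a line is rational, and that this property passes to preimages under proper surjective maps of varieties \cite[Thms.\ 3.3 and 2.7]{HM}. So the ring of formal rational functions on $\hat Y$ is $k(Y)$, and in particular $C$ is connected.

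A morphism from $\hat Y$ to projective space is given by formal rational functions, hence by a rational map on $Y$. This map is regular at the points of $C$, because it is so after completion. This gives the second claim. Applying it to the total space of $\mathcal E$ extends a formal section to a neighbourhood of $C$, and the section then extends across codimension two to $U$.
\end{proof}

\begin{proposition}\label{alg}
\begin{enumerate}[i)]
\item Let $\cH$ be a $p$-divisible group on $Y$, and $B$ an abelian scheme over $C'$ with an isomorphism $B[p^\infty]\cong\cH_{C'}$. Suppose that $B$ has a polarisation which comes, on $p$-divisible groups, from a homomorphism $\cH\to\cH^\vee$ over $Y$. Suppose also that $B[m]$ is constant for some $m\ge3$ prime to $p$. Then there is a polarised abelian scheme $A/Y$ with compatible isomorphisms $A_{C'}\cong B$ and $A[p^\infty]\cong\cH$.
\item Let $A_1,A_2$ be abelian schemes over $Y$. A homomorphism $A_{1,C'}\to A_{2,C'}$ and a homomorphism $A_1[p^\infty]\to A_2[p^\infty]$ which agree over $C'$ come from a unique homomorphism $A_1\to A_2$.
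\item An isomorphism over $C'$ between lisse sheaves on $Y$ extends uniquely to $Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may replace $C'$ by $C$. For {\it iii)} this is because $C'\to C$ is a universal homeomorphism. For {\it i)}, some power $\phi^r$ of the Frobenius of $C$ factors as $C\to C'\to C$. Pulling $B$ back to $C$ gives an abelian scheme with $p$-divisible group $\phi^{r*}\cH_C$. Modify it by the relative Frobenius isogeny $\cH_C\to\phi^{r*}\cH_C$. The result has $p$-divisible group $\cH_C$ and pulls back to $B$ on $C'$. The same device descends polarisations and homomorphisms. They descend first up to a power of $p$, and are integral because they are so on $p$-divisible groups.

Let $\mathcal A$ be the quasi-projective moduli scheme of abelian varieties with a polarisation of the given degree and a level $m$ structure. By the Serre--Tate theorem \cite[Thm.\ 1.2.1]{Katz}, $B$ and its polarisation lift uniquely to each infinitesimal neighbourhood of $C$, with $p$-divisible group $\cH$. This gives a morphism $\hat Y\to\mathcal A$. By Lemma \ref{g3} it extends to an open $U\supset C$, giving $A/U$. The formal isomorphisms $A[p^n]\cong\cH[p^n]$ are maps of vector bundles, so by the same lemma they are defined on $U$.

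It remains to extend $A$ to $Y$. Let $Y'$ be the normalisation of the closure of the graph of $U\to\mathcal A$ in $Y\times\mathcal A$. By purity, the $\ell$-adic Tate module of $A$ extends to a lisse sheaf on $Y$. The N\'eron--Ogg--Shafarevich criterion then shows that $Y'\to Y$ is proper. The isomorphism $A[p^\infty]\cong\cH$ extends over the normal scheme $Y'$ \cite[Cor.\ 1.2]{dJ2}. So on a curve in a fibre of $Y'\to Y$ the $p$-divisible group is constant. By Serre--Tate, the map from this curve to $\mathcal A$ is constant too. Thus $Y'\to Y$ is finite and birational, hence an isomorphism. This proves {\it i)}.

For {\it ii)}, Serre--Tate gives a section over $\hat Y$ of the scheme $\underline{\operatorname{Hom}}(A_1,A_2)$, which is a disjoint union of finite unramified $Y$-schemes. The section extends to a neighbourhood of $C$ by Lemma \ref{g3}, and then to $Y$ by normality. For {\it iii)}, argue in the same way with the finite \'etale schemes of isomorphisms modulo $\ell^n$.
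\end{proof}

\section{A curve in the basic locus}\label{s:curve}

We recall the Ekedahl--Oort stratification. The reduction of $\cP$ defines a Hecke-invariant morphism from $X$ to the stack of $G$-zips of type $\mu$. This stack has finitely many strata, indexed by certain $w\in\sW$ of length $0\le l(w)\le d$. The boundary of a stratum consists of strata of smaller length \cite{PWZ}.

Let $\mathcal I\le\cG(W)$ be the Iwahori subgroup. Let $\tau$ be the element of length zero in the double coset $\sW\sigma(\mu)(p)\sW$ of the extended affine Weyl group. A point of $X$ lies over the stratum $w$ exactly when its Frobenius is $\sigma$-conjugate under $\cG(W)$ to an element of $\mathcal Iw\tau\mathcal I$ \cite[Thm.\ 1.1]{Vie}.

Let $\omega=\det(\g_\cP/\Fil^0)^\vee$, which is the canonical bundle of $X$. The corresponding character of the Levi subgroup is ample in the sense of Goldring--Koskivirta, and is orbitally $p$-close once $p$ is large. By \cite[Thm.\ 3.2.3]{GK}, the closure of each stratum then carries a section of a positive power of $\omega$ whose non-vanishing locus is exactly that stratum.

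\begin{notat}
Let $X_j\subset X$ be the reduced closed subscheme lying over the strata of length at most $j$. Put $Z=X_1$. The $\tilde X_j$ are $\bG$-stable.
\end{notat}

\begin{proposition}\label{skeleton}
There is a finite morphism $\pi\colon X\to\PP^d$ such that each $X_j$ is the reduced preimage of a linear subspace of dimension $j$. In particular, $X_0$ is finite, $Z$ is a curve, and every irreducible component of $Z$ meets $X_0$. For every $V$, the $F$-isocrystal $\V_\cris$ has all slopes zero along $Z$.
\end{proposition}
\begin{proof}
Take the above sections on the closures of the strata of length $j$, and the zero section on $X_{j-1}$. They all vanish on the overlaps, so suitable powers glue to a section on $X_j$. As $\omega$ is ample, a further power lifts to a section $h_j$ on $X$, whose zero set on $X_j$ is $X_{j-1}$. We may take $h_0,\dots,h_d$ to be sections of the same power of $\omega$. They have no common zero, so they define a finite morphism $\pi$, and $X_j$ is cut out by $h_{j+1},\dots,h_d$. Since $X$ is smooth of dimension $d$, the map $\pi$ is flat. This gives the claims on components.

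For the slopes we follow G\"ortz--He \cite{GH}. An element of length zero is basic. Let $s$ be a simple reflection, and let $J$ be its orbit under $\operatorname{Ad}(\tau)\sigma$ in the affine Dynkin diagram. Outside type $A$, the automorphism group of a connected affine Dynkin diagram is not transitive on vertices. So $J$ contains no connected component of the diagram. It therefore defines a parahoric subgroup $P_J$, stable under $\operatorname{Ad}(\tau)\sigma$. We have $\mathcal Is\tau\mathcal I\subset P_J\tau$, and by Lang's theorem every element of $P_J\tau$ is $\sigma$-conjugate to $\tau$. Thus all points of $Z$ are basic. As $G$ is adjoint, their Newton cocharacter is trivial.
\end{proof}

\section{Rational structures along the curve}\label{s:rat}

In this section we construct a substitute for Betti cohomology along $Z$.

\begin{notat}
For $z\in\tilde Z(k)$, Proposition \ref{skeleton} gives a fibre functor on $\Rep(G)$ over $\A_f=\A_f^p\times\Q_p$, namely
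\[ \eta_z(V)=(V\otimes\A_f^p)\times\V_{\cris,z}^{\Phi=1}. \]
Its automorphism group $G_z$ is an inner form of $G$ over $\A_f$, and $\Gamma_z\le G_z(\A_f)$. Each class function $\theta\in\Q[G]^G$ defines a class function on $G_z$, which we also call $\theta$.
\end{notat}

\begin{definition}
A \emph{rational structure} at $z$ is a fibre functor $V\mapsto V_z$ over $\Q$, together with a $\otimes$-isomorphism $V_z\otimes\A_f\cong\eta_z(V)$. Its automorphism group $I$ is a $\Q$-form of $G_z$. The structure is \emph{adapted} if $I(\R)$ is compact and $\Gamma_z\cap I(\Q)$ is Zariski dense in $I$ and of finite index in $\Gamma_z$.
\end{definition}

\begin{lemma}\label{unique}
\begin{enumerate}[i)]
\item A $\Q$-form $I$ of $G_z$ on which all $\theta\in\Q[G]^G$ are defined over $\Q$ comes from a unique rational structure.
\item There is at most one adapted rational structure at $z$.
\item If there is one, then any compact subgroup of $\bG$ which normalises a finite index subgroup of $\Gamma_z$ is finite.
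\end{enumerate}
\end{lemma}
\begin{proof}
An automorphism of $G$ fixing all class functions is inner, and $G$ is adjoint. So the isomorphisms $G\to I$ which respect class functions form a $G$-torsor over $\Q$. Its base change to $\A_f$ is the torsor of $\eta_z$. Twisting by it gives a rational structure with group $I$, and any such structure has this torsor. This proves {\it i)}.

For an adapted structure, $\Q[I]$ is the set of regular functions on $G_z$ which take rational values on some finite index subgroup of $\Gamma_z$. So {\it ii)} follows from {\it i)}.

For {\it iii)}, let $M$ be compact and normalise $\Delta\le\Gamma_z$. As $\Delta$ is discrete, each of its elements has open centraliser in $M$. By Zariski density, some finite subset of $\Delta\cap I(\Q)$ has trivial centraliser in $I$, and hence in $\bG=I(\A_f^p)$. So the trivial subgroup is open in $M$.
\end{proof}

For $y\in\tilde X_0(k)$ the group $\Gamma_y$ is cocompact in $\bG$, because $X_0$ is finite. We first find one such point with a useful element in its stabiliser. The argument is a variant of the construction of special points by Langlands and Rapoport \cite{LR}.

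\begin{lemma}\label{special}
There are $y\in\tilde X_0(k)$ and $\gamma_0\in\Gamma_y$ such that $1$ is not an eigenvalue of $\gamma_0$ on the tangent space $T_y\tilde X$.
\end{lemma}
\begin{proof}
Write $\tau=\lambda(p)\dot w$ with $\dot w\in\cG(W)$ normalising $T_0$. By Lang's theorem, $\dot w=g^{-1}\sigma(g)$ for some $g\in\cG(W)$. The torus $T_p=gT_0g^{-1}$ is defined over $\Z_p$. It has a cocharacter $\nu_0$, conjugate to $\mu$, with $\sigma(\nu_0)(p)=g\tau\sigma(g)^{-1}$.

For $p$ large there is $t\in T_p(\F_p)$ on which the roots take distinct values, all different from $1$. Indeed, if $r$ is the rank, then $T_p(\F_p)$ has at least $(p-1)^r$ elements and only $O(p^{r-1})$ are excluded. Such a $t$ is strongly regular.

Adjoint groups satisfy weak approximation. So there is $\delta\in G(\Q)\cap\cG(\Z_p)$ reducing to $t$, whose centraliser $T$ is a maximal torus with $T(\R)$ compact. We may also prescribe $T$ at finitely many primes which split completely in a splitting field of $G$. Using one such prime for each conjugacy class of $\sW$, we arrange that the image of Galois in $\operatorname{Aut}X^*(T)$ meets every conjugacy class of $\sW$. It then contains $\sW$. The centraliser of $\delta$ in $\cG$ has the same special fibre as $T_p$, so after conjugating $T_p$ we may assume that they are equal.

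Some $h\in\X$ factors through $T_\R$. The special point $x=[h,1]$ of the tower is defined over $\bar\Q$. It is fixed by an element $\gamma_0\in\bG$ which acts on its Betti fibre as $\delta$. The eigenvalues of $\gamma_0$ on the tangent space at $x$ are the $\alpha(\delta)$, for $\alpha$ in some set $\Psi$ of roots of $T$.

Choose an $E$-embedding $\iota\colon\bar\Q\to\bar L$, and let $y$ be the reduction of $\iota(x)$. The eigenvalues of $\gamma_0$ on $T_y\tilde X$ are different from $1$. So the fixed locus of $\gamma_0$ is \'etale over $W$ at $y$, and $\iota(x)$ is a $W$-point. It remains to choose $\iota$ so that $y\in\tilde X_0$.

Trivialise $\cP$ at $\iota(x)$. By the crystalline comparison, $\gamma_0$ acts by an element of $\cG(W)$ which is geometrically conjugate to $\delta$. As $t$ is strongly regular, the two are conjugate under $\cG(W)$, and we may assume that they are equal. The filtration is then $\delta$-stable, so it is split by a cocharacter $\nu$ of $T_p$ which is conjugate to $\mu$. The Frobenius $b$ commutes with $\delta=\sigma(\delta)$, so $b\in T_p(L)$. Strong divisibility gives $b\in T_p(W)\sigma(\nu)(p)$. By Lang's theorem we may take $b=\sigma(\nu)(p)$.

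The roots take distinct values on $\delta$, so the Kodaira--Spencer isomorphism shows that
\[ \iota(\Psi)=\{\alpha:\langle\alpha,\nu\rangle=-1\}. \]
This set determines $\nu$. Galois elements acting on $X^*(T)$ through $\sW$ fix $E$. Composing $\iota$ with them, we can therefore replace $\nu$ by any $\sW$-conjugate, in particular by $\nu_0$. Then $b$ is $\sigma$-conjugate to $\tau$ under $\cG(W)$, so $y\in\tilde X_0$.
\end{proof}

\begin{lemma}\label{onepoint}
The point $y$ of Lemma \ref{special} has an adapted rational structure.
\end{lemma}
\begin{proof}
Let $\Gamma'$ be the kernel of the action of $\Gamma_y$ on $T_y\tilde X$. The endomorphisms of the $F$-crystal $\g_{\cP,y}$ form a finitely generated $\Z_p$-module. So $\Gamma_y$ acts on $\g_{\cP,y}/p$ through a finite group, and $\Gamma'$ has finite index by Theorem \ref{models} {\it iii)}.

Let $\gamma\in\gamma_0\Gamma'$. It has no eigenvalue $1$ on $T_y\tilde X$, so by Hensel's lemma it fixes a point of $\tilde\cS(W)$ lifting $y$. Regard this as a complex point
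\[ [h,g]\in G(\Q)\backslash\X\times G(\A_f)/\cG(\Z_p). \]
Then $\gamma$ acts on the Betti fibre by some $\delta\in G(\Q)$ fixing $h$. By the \'etale and crystalline comparisons, every component of $\gamma\in G_y(\A_f)$ is geometrically conjugate to $\delta$. The stabiliser of $h$ in $G(\R)$ is compact. Hence, for all $\gamma\in\gamma_0\Gamma'$, $\theta\in\Q[G]^G$ and $V\in\Rep(G)$,
\begin{equation}\label{traces}
\theta(\gamma)\in\Q\subset\A_f,\qquad|\tr(\gamma\mid\eta_y(V))|\le\dim V.
\end{equation}

Fix a prime $\ell_0\ne p$ at which $G$ is split. The image of $\Gamma'$ in $G(\Q_{\ell_0})$ contains a cocompact lattice, so it is Zariski dense \cite[Ch.\ II, Sec.\ 4]{Mar}.

For $V\in\Rep(G)$, let $R_V\subset\End\eta_y(V)$ be the linear span of $G_y$. It is a free $\A_f$-module, a form of the semisimple algebra spanned by $G$ in $\End V$, and its trace form is perfect. Choose $\gamma_1,\dots,\gamma_n\in\Gamma'$ which give a basis of $R_V$ at $\ell_0$. The matrix $(\tr(\gamma_0\gamma_i\gamma_j))_{i,j}$ has rational entries by \eqref{traces}, and is invertible at $\ell_0$. So it lies in $\operatorname{GL}_n(\Q)$, and the $\gamma_i$ are an $\A_f$-basis of $R_V$. The coordinates of any $\gamma\in\Gamma'$ are obtained by applying the inverse of this matrix to the numbers $\tr(\gamma_0\gamma_i\gamma)$. By \eqref{traces} they are rational, and bounded in $\R$ independently of $\gamma$.

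Thus the $\Q$-span of $\Gamma'$ is a $\Q$-form of $R_V$. The coordinate ring of $G_y$ is the union of the duals of the $R_V$. So the regular functions taking rational values on $\Gamma'$ form a $\Q$-form of this Hopf algebra. It defines a $\Q$-form $I$ of $G_y$ in which $\Gamma'\le I(\Q)$ is Zariski dense. As $\Gamma'$ is bounded in $I(\R)$, it preserves a positive definite form on a faithful real representation. By density so does $I$, and $I(\R)$ is compact.

Finally, $\gamma_0$ normalises $\Gamma'$, so it induces a $\Q$-automorphism of $I$ which becomes inner over $\A_f$. As $I$ is adjoint, $\gamma_0\in I(\Q)$. By \eqref{traces} each $\theta$ is rational on the dense subset $\gamma_0\Gamma'$ of $I(\Q)$, so it is defined over $\Q$. Now apply Lemma \ref{unique} {\it i)}.
\end{proof}

We now spread this structure along $Z$. On a smooth curve, $F$-isocrystals of slope zero are equivalent to $\Q_p$-local systems \cite{Crew}. So the $\V_\cris$ define $\Q_p$-local systems on the normalisation of $Z$.

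\begin{lemma}\label{fixed}
Let $\tilde D$ be a connected component of the normalisation of $\tilde Z$. The elements of $\bG$ which act as the identity on $\tilde D$ form a discrete cocompact subgroup $\Delta$.
\end{lemma}
\begin{proof}
Choose a point of $\tilde D$ above some $y\in\tilde X_0$, with completed local ring $k[[t]]$. A finite index subgroup $\Gamma_1\le\Gamma_y$ fixes this point, and so acts on $k[[t]]$. Let $R$ be the perfection of $k[[t]]$.

Local systems on $\operatorname{Spec}k[[t]]$ are constant. So over $W(R)[1/p]$ the $G$-isocrystal of $\cP$ is canonically identified with its fibre at $y$. The torsor $\cP$ therefore defines a $\Gamma_1$-equivariant morphism from $\operatorname{Spec}R$ to the Witt vector affine Grassmannian of $\cP_y$. This is an increasing union of perfections of projective schemes \cite{BS}. The morphism is not constant, since the generic and closed points lie in different Ekedahl--Oort strata.

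Its image lies in a bounded part of the Grassmannian. There, the automorphisms of $\cP_y$ which are trivial modulo some $p^n$ act trivially. These include a finite index subgroup $\Gamma_2\le\Gamma_1$, as in the proof of Lemma \ref{onepoint}. So $\Gamma_2$ fixes a non-constant element of $R$, and hence a non-zero $u\in tk[[t]]$. The extension $k((t))/k((u))$ is finite, so a finite index subgroup of $\Gamma_2$ acts trivially on $k[[t]]$. As $\tilde D$ is integral, this subgroup acts trivially on $\tilde D$. Thus $\Delta$ has finite index in $\Gamma_y$.
\end{proof}

\begin{proposition}\label{rational}
Every $z\in\tilde Z(k)$ has a unique adapted rational structure. These structures are $\bG$-equivariant, and their underlying fibre functors are all isomorphic.

After replacing $K^p$ by an open normal subgroup, the following holds on each component $D$ of the normalisation of $Z$. All $\V_\ell$ and $\V_\cris$ are constant on $D$, and so are the rational structures on their fibres.
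\end{proposition}
\begin{proof}
Uniqueness and equivariance follow from Lemma \ref{unique} {\it ii)}. Let $\tilde D$ and $\Delta$ be as in Lemma \ref{fixed}, and let $z,z'\in\tilde Z(k)$ lie below points of $\tilde D$. The discrete groups $\Gamma_z$ and $\Gamma_{z'}$ contain the cocompact group $\Delta$, so they contain it with finite index. Now $\Delta$ acts trivially on $\tilde D$, and by automorphisms on our local systems. So transport along any path in $\tilde D$ gives a $\Delta$-equivariant isomorphism $\eta_z\cong\eta_{z'}$. It carries an adapted structure at $z$ to one at $z'$.

By Lemma \ref{onepoint}, adapted structures exist on one $\bG$-orbit in $\tilde X_0$. As the level at $p$ is hyperspecial, $\bG$ acts transitively on the geometric connected components of the tower \cite[Lem.\ 2.2.5]{Kis}. By smoothness and properness, the same is true of $\tilde X$. So the image of this orbit meets every connected component of $X$. In each such component $Z$ is connected, by Proposition \ref{skeleton} and Lemma \ref{g3}. Lifting chains of irreducible components of $Z$ to $\tilde Z$, we reach every point of $\tilde Z(k)$ from this orbit. This proves the first assertions.

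The $p$-adic monodromy on $\tilde D$ commutes with $\Delta$, which is Zariski dense in the adjoint group $G_z\otimes\Q_p$. So it is trivial. The Galois group of $\tilde D$ over the corresponding component of the normalisation of $Z$ is the stabiliser of $\tilde D$ in $K^p$. This is compact and normalises $\Delta$, so it is finite by Lemma \ref{unique} {\it iii)}. There are finitely many such stabilisers up to conjugacy in $K^p$. Pass to an open normal subgroup meeting all of them trivially. Then each $\tilde D$ maps isomorphically to a component $D$, and the remaining assertions follow.
\end{proof}

\section{The motivic lift}

\begin{constr}\label{B}
Let $V$ be small, and let $\cH$ be as in Lemma \ref{bt}. Choose a $K^p$-stable $\hat\Z^p$-lattice $\Lambda\subset V\otimes\A_f^p$ and an integer $m\ge3$ prime to $p$. Replace $K^p$ by an open normal subgroup which satisfies Proposition \ref{rational} and acts trivially on $\Lambda/m\Lambda$. We construct an abelian scheme $B$ over the seminormalisation $Z'$ of $Z$.

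On a component $D$ of the normalisation, we have a constant rational structure $V_D$. The constant abelian scheme up to isogeny $V_D^\vee\otimes_\Q E_0$ has $H^1$ equal to $\V\otimes H^1(E_0)$, in the $\ell$-adic and the crystalline realisations. By \cite{dJ1}, the crystalline identification is a quasi-isogeny between its $p$-divisible group and $\cH_D$. So this isogeny class has a unique member $B_D$ with $p$-divisible group $\cH_D$ and with prime-to-$p$ cohomology $\Lambda\otimes H^1(E_0,\hat\Z^p)$.

The compact group $I(\R)$ preserves a positive definite form on $V_D$. By density of rational points, it preserves a rational one. As $I$ is an inner twist of $G$, this form comes from a $G$-invariant form $q$ on $V$. The fibre functors $V\mapsto V_z$ are all isomorphic, so $q$ is positive definite on every $V_z$. Tensor $q$ with the polarisation of $E_0$. A suitable positive integer multiple of the result gives a homomorphism $\cH\to\cH^\vee$ over $X$, and compatible polarisations of all the $B_D$.

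The fibre of $B_D$ at a point above $z\in Z(k)$ depends only on $V_z$, $\cH_z$ and $\Lambda$, and not on the branch through $z$. So the $B_D$ glue to a polarised abelian scheme $B/Z'$. It has $B[p^\infty]\cong\cH_{Z'}$, and $B[m]$ is constant.
\end{constr}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{skeleton}, we may apply Proposition \ref{alg} {\it i)} to $(\cH,B)$ on each connected component of $X$. Call the result $A(V)$. The crystalline isomorphism holds by construction. The $\ell$-adic isomorphisms hold over $Z'$, and hence over $X$ by Proposition \ref{alg} {\it iii)}.

Morphisms of representations and endomorphisms of $E_0$ induce compatible homomorphisms, up to isogeny, on $\cH$ and on $B$. So they act on the $A(V)$, by Proposition \ref{alg} {\it ii)}. The same statement shows that $A(V)$ is independent of all choices, up to a unique quasi-isogeny compatible with the realisations. It also gives Hecke equivariance, since $\cP$ and the rational structures are equivariant.

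We have so far worked on a finite Galois cover $X'\to X$. Its Galois group acts by quasi-isogenies on the Weil restriction of $A(V)$ to $X$. The image of the averaging idempotent is the required abelian scheme at the original level.

For the converse, the open stratum $X\setminus X_{d-1}$ is non-empty by Proposition \ref{skeleton}. Its points have Newton cocharacter $\bar\mu$ \cite{Wor}. There the slopes of $\V_\cris\otimes H^1_\cris(E_0)$ are the numbers $\frac12+\langle\lambda,\bar\mu\rangle$. The slopes of an abelian variety lie in $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{sparse}, $A(\g)$ exists, and its $H^1$ is a sum of copies of the local system of $\g$, up to the constant factor $H^1(E_0)$. The representation $\g$ is faithful and self-dual, so every $V$ is a direct summand of a sum of tensor powers of $\g$. Now {\it i)} follows from the K\"unneth formula. In the crystalline case we also use that $H^1_\cris(E_0)^{\otimes2}$ is a sum of Tate objects, and replace $\g^{\otimes n}$ by a suitable even power. This is possible because $\g$ is a summand of $\g\otimes\g$, by way of the Lie bracket.

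For {\it ii)}, take the polarised abelian scheme with level structure given by Construction \ref{B} and Proposition \ref{alg}. Its classifying map contracts no curve, by Lemma \ref{bt}. As $X$ is projective, the map is finite.
\end{proof}

\begin{corollary}\label{chow}
For $v$ as in Theorem \ref{main}, there is a Hecke-equivariant $\Q$-linear functor $\mu_G^{\rm mot}$ from small representations to relative Chow motives over $X$. The $\ell$-adic and crystalline realisations of $\mu_G^{\rm mot}(V)$ are naturally isomorphic to $\V_\ell$ and $\V_\cris$.
\end{corollary}
\begin{proof}
The relative Chow motive $h^1$ of \cite{DM} is an additive functor on abelian schemes up to isogeny. The quaternion algebra $Q=\End(E_0)\otimes\Q$ acts on $h^1(A(V))$ and on $h^1(E_0)$. Let $\mu_G^{\rm mot}(V)$ be the summand of $Q$-linear maps in $h^1(A(V))\otimes h^1(E_0)^\vee$, cut out by the separability idempotent of $Q$. In each realisation the commutant of $Q$ on $H^1(E_0)$ consists of scalars. So this summand realises to $\V$.
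\end{proof}

\section{Consequences and examples}

The lift is also compatible with Frobenius. At $\mu$-ordinary points, the semisimplicity statement below is proved in \cite{BST}.

\begin{corollary}
Let $v$ be as in Theorem \ref{main} and let $V$ be small. Then $A(V)$ and the $\ell$-adic isomorphisms of Theorem \ref{main} descend to a finite field which is independent of $\ell$. If $v$ is sparse, then for every representation of $G$, the Frobenius of every closed point of the special fibre acts semisimply on $\V_\ell$.
\end{corollary}
\begin{proof}
Choose a point $y\in X_0$ in each connected component of $X$. The abelian schemes $A(V)$ and $E_0$, the components, these points, and the quasi-isogenies $A(V)_y\sim V_y^\vee\otimes E_0$ are all defined over some $\F_q$. Lift $y$ to $\tilde y\in\tilde X$. Frobenius sends $\tilde y$ to $\tilde yg$ for some $g\in K^p$, and acts on the $\V_{\ell,y}$ through $g^{\pm1}$.

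Frobenius commutes with $\bG$, so $g$ normalises $\Gamma_{\tilde y}$. By Lemma \ref{unique} {\it iii)} it has finite order, and after enlarging $\F_q$ it is trivial. Our isomorphisms are then Frobenius-equivariant at one point of each component, so they descend. For the last claim take $V=\g$, and use that Frobenius acts semisimply on the Tate module of an abelian variety over a finite field.
\end{proof}

\begin{example}
Let $F$ be real quadratic. Let $H$ be of type $E_7$, equal to $E_{7(-25)}$ at one real place and compact at the other. For every large $p$ inert in $F$, the $27$-dimensional projective variety $X$ carries an abelian scheme of relative dimension $266$, with finite classifying map at small level. Its generic slopes are $0,\frac12,1$, with multiplicities $108,316,108$. The real form $E_{6(-14)}$ similarly gives a $16$-dimensional family of abelian varieties of dimension $156$.

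In both cases the geometric $\ell$-adic monodromy is Zariski dense in $G$. This follows from Borel's density theorem and the surjectivity of specialisation of fundamental groups. By \cite[Sec.\ 1.3]{Del}, no complex abelian scheme has such monodromy, so these families do not lift to $\cS$.
\end{example}

\begin{example}
Let $F$ be a cyclic quartic totally real field and $H$ of type $D_n$ with $n\ge5$. Suppose that its real forms are $\operatorname{PSO}(2,2n-2)$, $\operatorname{PSO}^*(2n)$ and two compact ones. This datum is not of abelian type. Every place above a prime inert in $F$ is sparse, so Theorem \ref{main2} applies to almost all of them.
\end{example}

\begin{remark}\label{limits}
Suppose that $v$ is sparse. To extend $\mu_G^{\rm mot}$ to a $\otimes$-functor on all of $\Rep(G)$, one would need algebraic cycles on powers of $A(\g)$ representing the $G$-invariant tensors, such as the Lie bracket. These are instances of the Tate conjecture over the function field of $X$, which we do not prove. If $v$ is not sparse, the converse in Theorem \ref{main} shows that the local system of $\g$ cannot be realised in the way used here.
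\end{remark}

\end{document}
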